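\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\pt}{\partial}
\newcommand{\lmd}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\PP}{\mathbf P}
\newcommand{\vn}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Unconditional well-posedness for Yang-Mills below the energy norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gavrus' global well-posedness theorem for the $3d$ Yang-Mills equation in $H^\sigma$, $\sigma>\frac56$, is unconditional. The global solution is the only distributional solution in the temporal gauge with the given data, even among those which are merely locally bounded in time with values in $H^{2/3}\times H^{-1/3}$. In any other gauge, all such solutions are gauge transforms of it. No smallness, energy inequality or space-time integrability is assumed.

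The proof uses:
\begin{enumerate}
\item A causal gauge which is elliptic in space-time.
\item Frequency-dependent time intervals, lengthened in finitely many steps.
\item A component of the equation which controls the potential along null rays, and takes the estimates below the exponent $\frac34$.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a compact matrix group with Lie algebra $\mathfrak g$. We study the Yang-Mills equation
\begin{equation}\label{YM}\tag{YM}
\mathbf D^\alpha F_{\alpha\beta}=0,\qquad F_{\alpha\beta}=\pt_\alpha A_\beta-\pt_\beta A_\alpha+[A_\alpha,A_\beta],\qquad \mathbf D_\alpha=\pt_\alpha+[A_\alpha,\cdot\,],
\end{equation}
on $\R^{3+1}$ with signature $(-,+,+,+)$. In terms of $A=(A_1,A_2,A_3)$ and $E_j=F_{0j}$ it reads
\begin{equation}\label{sys}
\pt_tA=E+\nabla A_0+N_1,\qquad \pt_tE=\Delta A-\nabla\dv A+N_2,\qquad \dv E=-N_0,
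\end{equation}
where $N_0=[A^k,E_k]$, $N_1=[A,A_0]$ and
\[
N_2=2[A^k,\pt_kA]-[A^k,\nabla A_k]+[\dv A,A]-[A_0,E]+[A^k,[A_k,A]].
\]
The last equation in \eqref{sys} is the Gauss constraint. A $G$-valued function $g$ acts on solutions by
\begin{equation}\label{gauge}
A_\alpha\mapsto gA_\alpha g^{-1}-\pt_\alpha g\,g^{-1},\qquad E\mapsto gEg^{-1}.
\end{equation}
The \emph{temporal gauge} is the condition $A_0=0$.

\begin{definition}
Let $s>\frac12$. A \emph{weak solution of class $H^s$} on an interval $J$ is a distributional solution of \eqref{sys} with $A_0,A\in L^\infty(K;H^s)$ and $E\in L^\infty(K;H^{s-1})$ for every compact $K\subset J$.
\end{definition}

The products are defined by \eqref{prod} below. The equations make $(A,E)$ continuous in time with values in $H^{s-2}$, so the data $(A,E)(t_0)$ are defined for every $t_0\in J$.

\subsection{Prior results}
Global solutions were obtained by Eardley and Moncrief \cite{EM} for regular data, and by Klainerman and Machedon \cite{KM} for finite energy data. Below the energy norm, Tao \cite{Tao} proved small data local well-posedness in the temporal gauge for $\sigma>\frac34$. Oh and Tataru \cite{OT} removed the smallness. The global problem was then treated by Gavrus.

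\begin{theorem}[{\cite[Theorem 1.5]{Gav}}]\label{ThmGav}
Let $\sigma>\frac56$. For all data in $H^\sigma\times H^{\sigma-1}$ obeying the constraint, the local solution in the temporal gauge extends to a distributional solution in $C_tH^\sigma\cap C^1_tH^{\sigma-1}(\R\times\R^3)$.
\end{theorem}

These solutions are patched together from those of \cite{Tao}, which are unique in an auxiliary space of $X^{s,b}$ type. This leaves room for other solutions with the same data, even in $C_tH^\sigma\cap C^1_tH^{\sigma-1}$.

The closest results excluding this concern the abelian Maxwell-Klein-Gordon system. Masmoudi and Nakanishi \cite{MN} proved unconditional uniqueness in the energy space, following work of Zhou \cite{Zhou} on a model problem. Pecher \cite{Pec} reached $s>0.914$ in the Coulomb gauge and $s>0.907$ in the Lorenz gauge.

\subsection{Main result}
We remove the auxiliary space from Theorem \ref{ThmGav}. The competing solution may also be rougher than the data, and may be given in any gauge.

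\begin{theorem}[Unconditional global well-posedness]\label{Main}
Let $\sigma>\frac56$, and let the data in $H^\sigma\times H^{\sigma-1}$ obey the constraint. Every weak solution of class $H^{2/3}$ with these data, on any interval containing the initial time, is a gauge transform of the global solution of Theorem \ref{ThmGav}. If it is in the temporal gauge, then it equals that solution.
\end{theorem}

In particular, a temporal weak solution of class $H^{2/3}$ which lies in $H^\sigma\times H^{\sigma-1}$ at one time does so at all times, and it extends globally. Theorem \ref{Main} follows at once from Theorem \ref{ThmGav} and the next result, in which neither solution needs to be regular.

\begin{theorem}\label{Uniq}
Consider two weak solutions of class $H^{2/3}$, one on an open interval $J$ and the other on an interval $J'\subset J$. Suppose that they have the same data at some $t_0\in J'$. Then they are related on $J'$ by a gauge transformation with $g(t_0)=1$. If both are in the temporal gauge, they coincide.
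\end{theorem}

Theorem \ref{Uniq} also makes the local theory of \cite{Tao,OT}, as stated in \cite[Corollary 1.4]{Gav}, unconditional in its whole range $\sigma>\frac34$.

The improvement over \cite{Gav} is in the uniqueness statement: we do not lower the exponent $\frac56$ for global existence. Nor do we reach the scaling exponent $\frac12$ for uniqueness, and we do not claim that $\frac23$ is optimal.

\subsection{Overview of the paper and methods}
Write $B^r$ for the Besov space $B^r_{2,\infty}\supset H^r$. A weak solution has \emph{class $B$} if $A_0,A\in L^\infty B^{2/3}$ and $E\in L^\infty B^{-1/3}$, locally in time. All our arguments apply to this larger class.

We work in the \emph{damped gauge}
\begin{equation}\label{damped}
A_0=\jb{D}^{-1}\dv A .
\end{equation}
It is a first order analogue of DeTurck's condition, and can be imposed on large rough solutions.

\begin{proposition}\label{PropGauge}
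For every $M$ there is $T_0>0$ with the following property. Given a weak solution on $[t_1,t_1+T]$, $T\le T_0$, of class $B$ with norm at most $M$, there is a $\mathfrak g$-valued function $V$ with
\[
V\in L^\infty B^{5/3},\qquad \pt_tV\in L^\infty B^{2/3},\qquad V(t_1)=0,
\]
such that $g=e^V$ transforms it into a weak solution of class $B$ obeying \eqref{damped}. The restriction of $V$ to $[t_1,t]$ depends only on the solution on $[t_1,t]$.
\end{proposition}

\begin{proposition}\label{PropUniq}
Two weak solutions of class $B$ on $(-T,T)$ which obey \eqref{damped} and agree for $t\le0$ also agree on $[0,T/4]$.
\end{proposition}

Section \ref{SecPre} collects notation and the one bilinear estimate that we quote. Section \ref{SecGauge} proves Proposition \ref{PropGauge} and defines the norms. Sections \ref{SecTri} and \ref{SecNL} estimate the nonlinearity when frequency $\nu$ is controlled only on time intervals of length $\nu^{-\eta}$. In Section \ref{SecEnd} we lower $\eta$ from $\frac56$ to almost $0$, and then estimate the difference of two solutions.

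\subsection{Reduction of Theorem \ref{Uniq} to Propositions \ref{PropGauge} and \ref{PropUniq}}
By translation and time reversal, take $t_0=0$ and consider $t\ge0$. Denote the solutions by $A_\alpha$ and $A'_\alpha$.

Extend the second solution to $t<0$ by the first. The result is a weak solution, because \eqref{sys} is of first order in time and the data match. Apply Proposition \ref{PropGauge} to both on $[-T,T]$, with $T$ small. The functions $V,V'$ agree for $t\le0$, and hence so do the transformed solutions. By Proposition \ref{PropUniq}, $g=e^{-V'}e^V$ maps $A_\alpha$ to $A'_\alpha$ on $[0,T/4]$, and $g(0)=1$.

Now suppose that such a $g$ exists on $[0,t_*)$, with $t_*\in J'$. Then
\[
\pt_\alpha g=gA_\alpha-A'_\alpha g .
\]
Since $G$ is compact and $B^{2/3}\subset L^{7/2}$, the function $\nabla g$ is bounded in $L^{7/2}$. Multiplication by $g$ is therefore uniformly bounded on $B^{2/3}$. Indeed, high frequencies of $g$ obey
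\[
\vn{P_\lmd g}_{L^{7/2}}\vn{P_{\ls\lmd}f}_{L^{14/3}}\ls\lmd^{-17/21}\vn f_{B^{2/3}},
\]
and the other interactions need only $g\in L^\infty$. So $\pt_\alpha g$ is bounded in $B^{2/3}$, and $g$ extends to $t_*$ with $g(t_*)-1\in B^{5/3}$. Transform the first solution by the time-independent function $g(t_*)$ and repeat the preceding argument at $t_*$. This continues $g$ to all of $J'$.

If $A_0=A_0'=0$, then $\pt_tg=0$ and $g=1$. \qed

\subsection{Heuristic remarks and other works}
The obstacle below $H^{3/4}$ is a low frequency potential, far from the light cone, acting on a high frequency wave. A wave traveling in direction $\om$ sees mainly $A_0+\om\cdot A$, and this sum behaves better than its two terms. Such a cancellation was found for Maxwell-Klein-Gordon by Machedon and Sterbenz \cite{MS}; see also \cite{KST}. Here it comes from the identity \eqref{nullid}, by inverting the Laplacian transverse to $\om$. That operator also appears in the parametrix of Rodnianski and Tao \cite{RT}.

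Improving the space-time regularity of a fixed solution by iteration is the strategy of \cite{MN,Pec}. Frequency-dependent time intervals were used by Koch and Tzvetkov \cite{KT}, and combined with $X^{s,b}$ spaces in \cite{IKT}. The basic null structure is that of \cite{KM}.

\section{Preliminaries}\label{SecPre}

\subsection{Notation}
Frequencies and modulations are dyadic numbers, and $\jb\lmd\simeq1+\lmd$. We write $v_\lmd=P_\lmd v$ for the spatial Littlewood-Paley projections, $\lmd\ge1$, where $P_1$ contains all low frequencies. The Leray projections are $\PP$ and $\PP^\perp$. The space-time Fourier variable is $\zeta=(\tau,\xi)$. Implicit constants may depend on the class $B$ norms of the solutions.

We have $\vn f_{B^r}=\sup_\lmd\lmd^r\vn{f_\lmd}_{L^2}$, and $L^\infty B^r$ is normed by $\sup_\lmd\lmd^r\vn{f_\lmd}_{L^\infty L^2}$. Bernstein's inequality gives
\begin{equation}\label{prod}
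B^{r_1}\cdot B^{r_2}\subset B^{\min(r_1,\,r_2,\,r_1+r_2-3/2)}\qquad\text{if } r_1+r_2>0,\quad r_1,r_2\ne\tfrac32 .
\end{equation}

Suppose that $g-1\in L^\infty B^{5/3}$ and $\pt_tg\in L^\infty B^{2/3}$. Then \eqref{gauge} preserves weak solutions of class $B$. To see this, mollify $g$ and $A_\alpha$ in space-time; the mollified $g$ is still an invertible matrix. The covariance of $F_{\alpha\beta}$ and $\mathbf D^\alpha F_{\alpha\beta}$ holds for smooth fields, and it passes to the limit by \eqref{prod} with slightly smaller indices.

A \emph{cutoff at scale $n$} is a smooth function $\chi(t)$, supported in an interval of length $O(1/n)$, with $\pt_t^j\chi=O_j(n^j)$. We denote by $\tilde\chi$ such a cutoff which equals $1$ on the support of $\chi$.

\subsection{Bilinear estimates}
A \emph{piece} of frequency $\lmd$, sign $\iota=\pm1$ and modulation $h$ is a function $v\in L^2(\R^4)$ with Fourier support in
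\[
|\xi|\simeq\lmd,\qquad \big|\tau-\iota|\xi|\big|\ls h .
\]
If $h\gtrsim\lmd$, we only require $|\xi|\ls\lmd$ in the first condition. To a point of the Fourier support we attach the \emph{direction} $\om=-\iota\xi/|\xi|$.

A \emph{rough piece} satisfies only $|\xi|\ls\lmd$, and is assigned a modulation $h\gtrsim\lmd$. Every product below has at most one rough factor.

\begin{lemma}\label{LemBil}
Let $v_1,v_2$ be pieces and $\lmd_*=\min(\lmd_1,\lmd_2)$. Then
\[
\vn{P_{\ls\mu}(v_1v_2)}_{L^2}\ls\big(\min(\mu,\lmd_*)\,\lmd_*\,h_1h_2\big)^{1/2}\vn{v_1}_{L^2}\vn{v_2}_{L^2}.
\]
\end{lemma}

For $h_j\ll\lmd_j$ this is the Klainerman-Machedon and Klainerman-Tataru estimate, in the form of \cite[Theorem 1.1]{Sel}. If $h_1\gtrsim\lmd_1$ and $v_2$ is not rough, it follows from Bernstein's inequality, which gives the constant $\min(\mu,\lmd_*)^{3/2}h_2^{1/2}$. Note that $\hat v_j$ may be replaced by $|\hat v_j|$.

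\section{The damped gauge}\label{SecGauge}

\subsection{Proof of Proposition \ref{PropGauge}}
Let $\Phi(z)=(e^z-1)/z$, so that $\pt_\alpha e^V\,e^{-V}=\Phi(\ad V)\pt_\alpha V$. The condition to be achieved is
\[
\Phi(\ad V)\pt_tV=e^{\ad V}A_0-\jb D^{-1}\dv\big(e^{\ad V}A-\Phi(\ad V)\nabla V\big).
\]
For small $V$ it takes the form
\[
(\pt_t+\jb D)V=A_0-\jb D^{-1}\dv A+\jb D^{-1}V+\mathcal N(V).
\]
Here $\mathcal N$ is a power series. Each of its terms contains, up to order zero multipliers, one factor $A_\alpha$ or $\nabla V$ and at least one undifferentiated factor $V$. The space $B^{19/12}$ is an algebra and acts on $B^{2/3}$. Hence, when $\vn V_{B^{19/12}}$ is small,
\[
\vn{\jb D^{-1}V+\mathcal N(V)}_{B^{2/3}}\ls\vn V_{B^{19/12}}\big(1+M+\vn V_{B^{5/3}}\big),
\]
with the corresponding bound for differences.

If $(\pt_t+\jb D)V=f$ and $V(t_1)=0$, then $\vn{V_\lmd}_{L^\infty L^2}\ls\min(T,\lmd^{-1})\vn{f_\lmd}_{L^\infty L^2}$. Therefore
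\[
\vn V_{L^\infty B^{5/3}}+T^{-1/12}\vn V_{L^\infty B^{19/12}}\ls\vn f_{L^\infty B^{2/3}} .
\]
For small $T$ we obtain a contraction on a ball of radius $O(M)$ in the norm on the left. The iteration is causal, and the equation gives the bound on $\pt_tV$. \qed

\subsection{The first order system}
Assume \eqref{damped}. At frequencies $\lmd\ge2$ put
\[
u_\pm=\PP A\mp i|D|^{-1}\PP E,\qquad a=\PP^\perp A,\qquad f=|D|^{-1}\PP^\perp E,\qquad \Lambda=|D|^2\jb D^{-1}.
\]
Then $\PP A=\frac12(u_++u_-)$, $\PP E=\frac i2|D|(u_+-u_-)$ and $\nabla A_0=-\Lambda a$. The constraint gives $|D|f=-\nabla\Delta^{-1}N_0$. Thus \eqref{sys} implies
\begin{equation}\label{half}
\begin{aligned}
(\pt_t\mp i|D|)u_\pm&=\PP N_1\mp i|D|^{-1}\PP N_2,\\
(\pt_t+\Lambda)a&=\PP^\perp N_1-\nabla\Delta^{-1}N_0,\\
(\pt_t+\Lambda)f&=|D|^{-1}\PP^\perp N_2-\Lambda|D|^{-1}\nabla\Delta^{-1}N_0 .
\end{aligned}
\end{equation}
We call $u_\pm$ the \emph{hyperbolic} components and $a,f$ the \emph{elliptic} components. At $\lmd=1$ the components are $P_1A$ and $P_1E$. They count as elliptic, and we put their linear terms on the right side.

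Each component thus solves $(\pt_t-\mathcal L)v_\lmd=S_\lmd$ with $\mathcal L\in\{\pm i|D|,-\Lambda,0\}$. By \eqref{prod},
\begin{equation}\label{fixed}
v\in L^\infty B^{2/3},\qquad \pt_tA\in L^\infty B^{-1/3},\qquad S,\ A\otimes A\in L^\infty B^{-1/6}.
\end{equation}

\subsection{The norms}
Fix $\beta=\frac1{50}$. Given a frequency $\lmd$ and an inverse time scale $n\ge1$, set $h=n+|\tau\mp|\xi||$ for $u_\pm$, and $h=n+|\tau|+\lmd$ for elliptic components. Define
\begin{gather*}
\gamma=\Big(\frac hn\Big)^\beta\Big(1+\frac h{\lmd+n}\Big)^{-1/4},\\
\vn v_{X_{\lmd,n}}=\lmd^{1/2}\vn{h^{1/2}\gamma^{-1}\hat v}_{L^2},\qquad
\vn S_{Y_{\lmd,n}}=\lmd^{1/2}\vn{h^{-1/2}\gamma^{-1}\hat S}_{L^2}.
\end{gather*}
Shifting $\tau$ by $\tau'$ changes the weights by a factor $O(\jb{\tau'/n})$. So cutoffs at scale $n$ act boundedly on both spaces. Also
\begin{gather}
\vn v_{X_{\lmd,n}}\simeq\vn{(\pt_t+n-\mathcal L)v}_{Y_{\lmd,n}},\label{inv}\\
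\vn S_{Y_{\lmd,n}}\ls(\lmd/n)^{1/2}\vn S_{L^2},\qquad \vn v_{L^2}\ls(\lmd n)^{-1/2}\vn v_{X_{\lmd,n}}.\label{L2}
\end{gather}
If $n\le n'$, a cutoff $\chi$ at scale $n$ is a sum of $O(n'/n)$ cutoffs $\chi'$ at scale $n'$. Comparing the weights gives
\begin{equation}\label{cover}
\vn{\chi v}_{X_{\lmd,n}}\ls(n'/n)^2\sup_{\chi'}\vn{\chi'v}_{X_{\lmd,n'}}.
\end{equation}

Finally, $v\in X_{\lmd,n}$ is a sum of pieces $v^h$ with modulations $h\ge n$, and
\begin{equation}\label{pieces}
\vn{v^h}_{L^2}\ls(\lmd h)^{-1/2}\gamma\,\vn v_{X_{\lmd,n}},\qquad\sum_h\gamma\ls\jb{\lmd/n}^\beta .
\end{equation}
The pieces of an elliptic component have $h\gtrsim\lmd$.

\section{Trilinear estimates}\label{SecTri}

Consider three pieces whose Fourier variables satisfy $\zeta_1+\zeta_2+\zeta_3=0$. Conjugating a piece preserves its directions, so this also covers $\zeta_3=\zeta_1+\zeta_2$. Let $v_1$ have the lowest frequency $\mu$, and let $v_2,v_3$ have frequency $\simeq\lmd$. Put
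\[
H=\max_jh_j,\qquad h'=\max(h_2,h_3),\qquad\alpha=\min\big(1,(H/\mu)^{1/2}\big),\qquad k=\frac{|\xi_1\wedge\xi_2|}{|\xi_2|}.
\]

\begin{lemma}\label{LemAngle}
If $H\ll\mu$, then $|\om_i-\om_j|\ls\alpha$ for all $i,j$. In every case $k\ls\mu\alpha$.
\end{lemma}

\begin{proof}
The null vectors $(\iota_j|\xi_j|,\xi_j)$ add up to $(O(H),0)$. Take the Minkowski square of the sum of two of them. This gives $|\xi_i||\xi_j||\om_i-\om_j|^2\ls H|\xi_l|$, where $l$ is the third index. The claims follow.
\end{proof}

Let $\mathcal T$ be the integral of $|\hat v_1\hat v_2\hat v_3|$ over $\zeta_1+\zeta_2+\zeta_3=0$, restricted to $k^2\ls\mu d$. By Lemma \ref{LemAngle} there is no restriction when $d=\min(H,\mu)$.

\begin{lemma}\label{LemTri}
Normalize $\vn{v_j}_{L^2}=1$. Then
\begin{equation}\label{tri}
\alpha\mathcal T\ls\mu^{1/2}(h_1h_2h_3)^{1/2}\min(1,\mu/H)^{1/2}K,\qquad K=1+\min(\lmd/\mu,\,d/h')^{1/2}.
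\end{equation}
If $v_2,v_3$ are not rough, then with no condition on $\tau_1$,
\begin{equation}\label{low}
\mathcal T\ls\mu\,\min(\lmd/\mu,\,d/h')^{1/2}(h_2h_3)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{low} with $\lmd/\mu$ is Lemma \ref{LemBil} for $v_2v_3$. For the other bound, let $h_2\le h_3$ and fix $\zeta_3$. Then $\xi_1$ lies in a cylinder of volume $O(\mu^2d)$, and for each $\xi_1$ the variable $\tau_1$ lies in an interval of length $O(h_2)$. Cauchy-Schwarz gives $\mathcal T\ls\mu d^{1/2}h_2^{1/2}$, as required.

For \eqref{tri}, note that $\alpha\mu H^{-1/2}=\mu^{1/2}\min(1,\mu/H)^{1/2}$. If $H=h'$, place the factor with that modulation in $L^2$ and apply Lemma \ref{LemBil} to the other two. If $H=h_1$, use \eqref{low}. When $v_2$ or $v_3$ is rough, Bernstein's inequality gives $\mathcal T\ls\mu(h_2h_3)^{1/2}$ instead.
\end{proof}

The next estimate exploits transversality.

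\begin{lemma}\label{LemCap}
Let $\phi$ be a piece of frequency $\lmd$ and modulation $h\ll\lmd$, whose directions $\om$ lie in a cap of radius $O(k/\lmd)$. Let $v_j$ be a piece of frequency $\mu_j$ and modulation $h_j$. Set
\[
\Theta_j=|\om_j-\om|+(h_j/\mu_j)^{1/2}+\min\Big(1,\frac k{\min(\mu_j,\lmd)}\Big),
\]
omitting the first term if $h_j\gtrsim\mu_j$. Then
\[
\Big\|\int\Theta_j\,|\hat v_j(\zeta_0\mp\zeta)|\,|\hat\phi(\zeta)|\,d\zeta\Big\|_{L^2_{\zeta_0}}\ls\min(k,\mu_j)(hh_j)^{1/2}\vn{v_j}_{L^2}\vn\phi_{L^2}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{LemBil} handles the third term of $\Theta_j$, and also the first when $\mu_j\le k$. For the second term use Cauchy-Schwarz: for fixed $\zeta_0$, the variable $\zeta$ lies in a set of measure $O(\min(k,\mu_j)^2\mu_jh)$.

It remains to treat the first term when $\mu_j>k$. Write $\zeta=(\iota r+\varsigma,r\Omega)$ with $|\varsigma|\ls h$ and $\Omega\in S^2$, and fix $\zeta_0,\varsigma,\Omega$. The quantity $\tau_j-\iota_j|\xi_j|$ is a monotone function of $r$. Its derivative has absolute value $1-\om\cdot\om_j=\frac12|\om_j-\om|^2$. Hence $\int|\om_j-\om|^2dr\ls h_j$ over the support, and so $\int|\om_j-\om|^2d\zeta\ls k^2hh_j$. Cauchy-Schwarz completes the proof.
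\end{proof}

\section{The nonlinear estimate}\label{SecNL}

\begin{proposition}\label{PropNL}
Let $0.166\le\delta\le\frac16$, $0\le\eta\le\frac56$ and $n,R\ge1$. Fix a frequency $\lmd$ and a cutoff $\chi$ at scale $n$, and put $n_\nu=n\max(1,\nu/\lmd)^\eta$. Consider a weak solution of class $B$ obeying \eqref{damped}. Suppose that all its components satisfy
\begin{equation}\label{hyp}
\vn{\chi'v_\nu}_{X_{\nu,n'}}\ls R\nu^{-\delta}
\end{equation}
for all $\nu$, all $n'\ge n_\nu$, and all cutoffs $\chi'$ at scale $n'$ supported within $O(1/n)$ of $\operatorname{supp}\chi$.
\begin{enumerate}
\item If $\lmd\ge n$, then with $\kappa_*=(\lmd^\eta/n)^{\delta/(1-\eta)}$,
\[
\vn{\chi S_\lmd}_{Y_{\lmd,n}}\ls R^4\lmd^{-\delta}\Big(n^{-\delta}+(\kappa_*+\kappa_*^2)(\lmd/n)^{-1/400}\Big).
\]
\item Let $\eta=0$, and let a second solution satisfy the same hypotheses. Suppose that $\vn{\chi'(v-v')_\nu}_{X_{\nu,n}}\ls\varrho\nu^{-\delta}$ for all components, all $\nu$, and all such cutoffs $\chi'$ at scale $n$. Then, with no restriction on $\lmd$,
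\[
\vn{\chi(S-S')_\lmd}_{Y_{\lmd,n}}\ls R^3n^{-\delta}\varrho\,\lmd^{-\delta}.
\]
\end{enumerate}
\end{proposition}

\subsection{Normalization and the cubic term}\label{SubNorm}
All expressions below are multilinear of degree at most four, so we take $R=1$. The linear terms at $\lmd=1$ gain $n^{-1}$ by \eqref{L2}, and we discard them.

Rescale by $v\mapsto n^{-1}v(t/n,x/n)$. This turns $X_{\nu,n'}$ into $X_{\nu/n,n'/n}$. From now on the time scale is $1$, frequencies are at least $1/n$, and $n_\nu=\max(1,\nu/\lmd)^\eta$. The right side of \eqref{hyp} becomes
\[
\ep_\nu=\kappa\nu^{-\delta}\le1,\qquad\kappa=n^{-\delta}.
\]
Moreover $\kappa_*=\kappa\lmd^{q-\delta}$, where $q=\delta/(1-\eta)$. Frequencies $\lmd<1$ occur only in part (2).

Let $z_\nu=\nu^{-1}P_\nu(A\otimes A)$. By \eqref{fixed},
\begin{equation}\label{Linf}
\vn{v_\nu}_{L^\infty L^2}+\vn{z_\nu}_{L^\infty L^2}+\nu^{-1}\vn{\pt_tA_\nu}_{L^\infty L^2}\ls\nu^{-1/2}\ep_\nu .
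\end{equation}
We claim that for cutoffs $\chi'$ at scale $n_\nu$,
\begin{equation}\label{z}
\vn{\chi'P_\nu(A\otimes A)}_{L^2}\ls\ep_\nu\min(1,\nu^{1/2}).
\end{equation}
For $\nu\le1$ this follows from Bernstein's inequality, with one factor in $L^\infty L^2$ and the other in $L^2$.

For $\nu\ge1$ use Lemma \ref{LemBil} and \eqref{pieces}. Inputs of frequency $\ls\nu$ contribute
\[
\sum_{\mu\ls\nu}(\mu/\nu)^{1/2}\ep_\mu\ep_\nu\jb\mu^\beta\nu^\beta\ls\ep_\nu^2\nu^{2\beta}.
\]
Two inputs of frequency $\nu'\gg\nu$ contribute $(\nu/\nu')^{1/2}\ep_{\nu'}^2\nu'^{2\beta}$ on each of $O(n_{\nu'}/n_\nu)\ls\nu'/\nu$ time intervals. Square summing over the intervals and then summing in $\nu'$ gives $\ep_\nu^2\nu^{2\beta}$ again. Since $2\beta<\delta$, \eqref{z} follows.

Thus $\chi'z_\nu$ is a rough piece of modulation $\nu+n_\nu$, with the same bound \eqref{pieces} as the pieces of the components. We regard the cubic term as a quadratic expression in $z$ and $A$.

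\subsection{Decomposition into blocks}
We pair $\chi S_\lmd$ with a test function in the unit ball of the dual of $Y_{\lmd,1}$. Its pieces have $L^2$ norm $O(\lmd^{1/2}h^{-1/2}\gamma^{-1})$. For a hyperbolic output it may be taken divergence-free. The two inputs are multiplied by $\chi$ and $\tilde\chi$ and are split into pieces.

Let $\mu$ and $\lmd_{\max}$ be the smallest and the largest of the three frequencies. The multiplier of every term in \eqref{half} is
\begin{equation}\label{mult}
O(\alpha\,\lmd_{\max}/\lmd).
\end{equation}
This is immediate if $H\gtrsim\mu$. Otherwise all three factors are hyperbolic, hence divergence-free. Then only $2[A^k,\pt_kA]-[A^k,\nabla A_k]$ contributes. In both terms the derivative is contracted with another of the three factors, and Lemma \ref{LemAngle} gives the gain $\alpha$.

By \eqref{tri}, a block with input frequencies $\nu,\nu'\ls\lmd$, or any block if $\eta=0$, is bounded by
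\begin{equation}\label{block}
\ep_\nu\ep_{\nu'}\,\gamma\gamma'\gamma_{\rm test}^{-1}\min(1,\mu/H)^{1/2}K .
\end{equation}
We have $\gamma\le h^\beta$ and $\gamma_{\rm test}^{-1}\ls h_{\rm test}^{-\beta}(1+H/\jb\mu)^{1/4}$. Summing over the three modulations therefore gives
\begin{equation}\label{modsum}
\sum\gamma\gamma'\gamma_{\rm test}^{-1}\min(1,\mu/H)^{1/2}\ls\min(\mu^{1/2},\mu^{2\beta}).
\end{equation}

\subsection{Low-high interactions: the good region}\label{SubGood}
Let input $1$ have frequency $\mu\ls\lmd$, let input $2$ have frequency $\simeq\lmd$, and give the test function the index $3$. For a large constant $C$, define the \emph{bad region} by
\begin{equation}\label{bad}
\mu\ge C,\qquad\lmd\ge C\mu^{6/5},\qquad k^2\ge C\mu^{6/5}h'.
\end{equation}
Outside this region $K\ls\jb\mu^{1/10}$. Since $2\beta+\frac1{10}<\delta$, the contribution of its complement is at most
\begin{equation}\label{goodsum}
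\ep_\lmd\sum_\mu\ep_\mu\min(\mu^{1/2},\mu^{2\beta})\jb\mu^{1/10}\ls\kappa\ep_\lmd .
\end{equation}

\subsection{The bad region: reduction to a null component}
In \eqref{bad} we have $h'\ls\mu^{4/5}$, so factors $2$ and $3$ are hyperbolic. The region does not depend on the component or the modulation of input $1$. Localize $k$ dyadically and put $d=k^2/\mu$.

Call a term \emph{harmless} if its multiplier is $O(\alpha(\mu/\lmd+h'/d))$. The last factor cancels $K$. So harmless terms are summed as in \eqref{goodsum}, with $\log\mu$ in place of $\mu^{1/10}$. The terms in which input $1$ is $z$ are harmless.

Suppose next that input $2$ is $u_\iota$ and the output is $u_{-\iota}$. Then $h_1\gtrsim\lmd$, so $\min(1,\mu/H)^{1/2}K\ls1$. Also $\gamma_1\ls\mu^\beta(\mu/h_1)^{1/4-\beta}$. The sum over modulations is $O(\mu^{2\beta})$, and \eqref{goodsum} applies again.

Now let input $2$ and the output both be $u_\iota$, with $\zeta_3=\zeta_1+\zeta_2$. Put
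\[
\om=\om_2,\qquad L=\pt_t+\om\cdot\nabla,\qquad A_L=A_0+\om\cdot A .
\]
The terms $N_1$, $-[A_0,E]$ and $2[A^k,\pt_kA]$ contribute to \eqref{half}, respectively,
\[
-\tfrac12[A_0,u_\iota],\qquad-\frac{|\xi_2|}{2|\xi_3|}[A_0,u_\iota],\qquad-\frac{|\xi_2|}{|\xi_3|}[\om\cdot A,u_\iota],
\]
with $A_0,A$ at frequency $\mu$. Their sum is $-[A_L,u_\iota]$ up to a harmless term, since $\om\cdot A$ carries a factor $\alpha$.

All other terms are harmless. In $[\dv A,A]$ the low input is elliptic and the multiplier is $O(\mu/\lmd)$. In the rest, a derivative is contracted with a divergence-free high frequency factor, and the multiplier is $O(k/\lmd)$.

It remains to estimate $[\tilde\chi P_\mu A_L,\chi u_\iota]$. Let the index $a$ run over an orthonormal basis of $\om^\perp$, and put $\rho=\om\cdot E$. Contracting \eqref{YM} with $L$ gives
\[
-L\rho-[A_L,\rho]+\mathbf D^a\big(\pt_aA_L-LA_a+[A_a,A_L]\big)=0 .
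\]
Equivalently,
\begin{equation}\label{nullid}
\begin{gathered}
\Delta_\perp A_L=L\Gamma+Q,\qquad\Gamma=\rho+\dv_\perp A,\\
Q=[A_L,\rho-\dv_\perp A]-2\pt^a[A_a,A_L]+[A^a,LA_a]-[A^a,[A_a,A_L]].
\end{gathered}
\end{equation}
This identity is polynomial in $\om$, so we may use it on the Fourier side with $\om=\om_2$. After multiplying by $\tilde\chi$,
\[
\tilde\chi A_L=\Delta_\perp^{-1}\big(L(\tilde\chi\Gamma)-(\pt_t\tilde\chi)\Gamma+\tilde\chi Q\big),
\]
and the symbol of $\Delta_\perp^{-1}$ has size $k^{-2}$.

The symbol of $L$ is $i\ell$, with $\ell=\tau_1+\om\cdot\xi_1$. We have $\tau_1=\iota(|\xi_1+\xi_2|-|\xi_2|)+O(h')$, and Taylor expansion gives
\begin{equation}\label{ell}
|\ell|+1\ls h'+k^2/\lmd=d\,(h'/d+\mu/\lmd).
\end{equation}
The multiplier of $\Gamma$ is $O(k)$ on hyperbolic components and $O(\mu)$ on elliptic ones. In both cases it is $O(\mu\alpha)$. Hence the two terms containing $\Gamma$ are harmless.

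\subsection{The bad region: the term $Q$}\label{SubQ}
Split the inputs of $Q$ into pieces $v_4,v_5$ with frequencies $\mu_4\le\mu_5$. Then $\zeta_1=\zeta_4+\zeta_5$ and $\mu_5\gtrsim\mu$. In the term $[A^a,LA_a]$, the cutoff $\tilde\chi$ is placed on the first factor, and a larger cutoff is placed inside $L$.

Let $\Theta_j$ be as in Lemma \ref{LemCap}, and let $\ell_j=\tau_j+\om\cdot\xi_j$. On the piece $v_j$ we have the following bounds.
\begin{itemize}
\item The multiplier of $A_L$ is $O(\Theta_j)$.
\item The multipliers of $\rho$, $\dv_\perp A$ and $A\otimes A$ are $O(\mu_j\Theta_j)$.
\item $\Theta_j\gtrsim k/\mu_5$, and $|\ell_j|\ls\mu_j\Theta_j^2$ if $v_j$ is not rough.
\end{itemize}
Since $\ell=\ell_4+\ell_5$, we also have $|\ell_j|\le|\ell|+|\ell_4\ell_5|^{1/2}$. So the multiplier of $Q$ is
\[
O\big(\mu_5\Theta_4\Theta_5+|\ell|\big),
\]
where $|\ell|$ arises only from $[A^a,LA_a]$.

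For the first term, note that $|\om_2-\om_3|\ls k/\lmd$. Decompose factors $2$ and $3$ into caps of this radius. The weight $\Theta_5$ changes by a bounded factor if $\om_2$ is replaced by $\om_3$. Apply Cauchy-Schwarz in the variable $\zeta_4+\zeta_2=\zeta_3-\zeta_5$, use Lemma \ref{LemCap} twice, and sum over the caps by Cauchy-Schwarz. The block is bounded by
\begin{equation}\label{quad}
\ep_\lmd\,\ep_{\mu_4}\ep_{\mu_5}\,\gamma_2\gamma_3^{-1}\gamma_4\gamma_5\,(\mu_5/\mu_4)^{1/2}\min(1,\mu_4/k).
\end{equation}

For the term $|\ell|$, estimate $|\hat v_4|*|\hat v_5|$ in $L^2$ by Lemma \ref{LemBil}, and then use \eqref{low}. By \eqref{ell},
\[
k^{-2}|\ell|\,\mu\min(\lmd/\mu,d/h')^{1/2}\ls1 .
\]
This gives \eqref{quad} with the last two factors replaced by the smaller quantity $(\mu_4/\mu_5)^{1/2}$.

We now sum. By \eqref{bad}, $\sum\gamma_2\gamma_3^{-1}\ls(k^2\mu^{-6/5})^\beta$ and $\mu^{3/5}\ls k\ls\mu$. By \eqref{pieces}, $\sum\gamma_j\ls\jb{\mu_j}^\beta$ for $j=4,5$.

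\emph{Case $\mu_5\simeq\mu$.} The sum over $\mu_4$ is dominated by $\mu_4\simeq k$, and the sum over $k$ by $k\simeq\mu^{3/5}$. We obtain
\[
\ep_\lmd\kappa^2\sum_{\mu\ge1}\mu^{\frac12+\beta-\delta}\big(\mu^{3/5}\big)^{\beta-\delta-\frac12}
=\ep_\lmd\kappa^2\sum_{\mu\ge1}\mu^{\frac15-\frac85(\delta-\beta)}\ls\ep_\lmd\kappa^2,
\]
because $\delta-\beta>\frac18$.

\emph{Case $\mu\ll\mu_4\simeq\mu_5\ls\lmd$.} We obtain $\ep_\lmd\kappa^2\sum_{\mu\ge1}\mu^{3\beta-2\delta}\ls\ep_\lmd\kappa^2$.

\emph{Case $\mu_4\simeq\mu_5\simeq\nu=x\lmd$ with $x\gg1$.} Split $\tilde\chi$ into $O(x^\eta)$ cutoffs at scale $n_\nu$ and apply \eqref{quad} to each. After summing over modulations, $k$ and $\mu$, this gives $\ep_\lmd\ep_\nu^2x^{\eta+2\beta}\lmd^{3\beta}$.

There is a second bound. By \eqref{Linf} and Bernstein's inequality, this part of $\tilde\chi P_\mu Q$ has $L^2$ norm $O(\mu^{3/2}\ep_\nu^2)$. The same holds for each of its coefficients as a polynomial in $\om$. Use \eqref{low}, $k\gtrsim\mu^{3/5}$ and $\mu\ls\lmd^{5/6}$ to obtain $\ep_\lmd\ep_\nu^2\lmd^{5/4}$. The total contribution of this case is therefore at most
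\begin{equation}\label{sumQ}
\ep_\lmd^3\sum_{x\ge1}x^{-2\delta}\min\big(x^{\eta+2\beta}\lmd^{3\beta},\,\lmd^{5/4}\big).
\end{equation}

\subsection{High-high interactions}\label{SubHH}
Let both inputs have frequency $\simeq\nu=x\lmd$ with $x\gg1$. If $\lmd<1$, then $\eta=0$ and $K\ls1$. In that case \eqref{block} and \eqref{modsum} give $\sum_\nu\ep_\nu^2\lmd^{1/2}\ls\kappa\ep_\lmd$. So assume $\lmd\ge1$.

Let $\psi$ be the piece of the test function with modulation $p$. First we give a bound which uses only \eqref{Linf}. It places $\lmd$ times the source, before its output multiplier is applied, in $L^\infty L^1$ with norm $O(\ep_\nu^2)$. Lemma \ref{LemBil} for $\psi^2$ and Bernstein's inequality give
\[
\vn\psi_{L^4L^\infty}\ls\lmd^{5/4}p^{1/2}\vn\psi_{L^2},\qquad\vn\psi_{L^2L^\infty}\ls\lmd^{3/2}\vn\psi_{L^2}.
\]
Use the first for $p\le\lmd$ and the second for $p>\lmd$. After summing in $p$, the contribution is
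\begin{equation}\label{crude}
O\big(\ep_\nu^2\lmd^{3/4}\big).
\end{equation}

Next suppose that $m:=x^\eta\le\lmd$, and put $D=\max(p,m)$. Write $\chi=\sum\chi_J$ with $O(m)$ cutoffs at scale $m$. Multiply one input by $\chi_J$, and multiply the other input and $\psi$ by $\tilde\chi_J$.

Decompose $\tilde\chi_J\psi$ into pieces of modulation $h\ge D$, the first of which contains all lower modulations. Their $L^2$ norms are $O((D/h)^2\vn\psi_{L^2})$ in $\ell^2_J$. Passing to $\ell^1_J$ costs $m^{1/2}$. The inputs have modulations $h_2,h_3\ge m$. With $H=\max(h,h')$, \eqref{mult} and \eqref{tri} bound the sum over $J$ by
\[
\ep_\nu^2\,m^{1/2}\Big(\frac Dh\Big)^2\Big(\frac hp\Big)^{1/2}\gamma_\psi^{-1}
\cdot\Big(\frac{h_2h_3}{m^2}\Big)^\beta\min\Big(1,\frac\lmd H\Big)^{1/2}\Big[1+\min\Big(x,\frac{\min(H,\lmd)}{h'}\Big)^{1/2}\Big].
\]
Sum the factors after the dot over $h_2$ and $h_3$. For $h\le\lmd$ the result is at most
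\[
\lmd^{2\beta}+(h/m)^{2\beta}\min(x,h/m)^{1/2-2\beta}.
\]
For $h>\lmd$ it is at most the value at $h=\lmd$ times $(\lmd/h)^{1/2-2\beta}$. The sum over $h$ is thus dominated by $h=D$. Apart from the factor $\ep_\nu^2$, we obtain
\[
m\lmd^{2\beta}\quad\text{if }p\le m,\qquad\quad m^{1/2}\lmd^{2\beta}+p^\beta\min(xm,p)^{1/2-2\beta}\quad\text{if }m\le p\le\lmd .
\]
For $p>\lmd$ we obtain the value at $p=\lmd$ times $(\lmd/p)^{1/4-2\beta}$.

Sum in $p$ and combine with \eqref{crude}, which also covers $m>\lmd$. The high-high interactions contribute at most
\begin{equation}\label{sumHH}
\ep_\lmd^2\log(2\lmd)\sum_{x\ge1}x^{-2\delta}\Big[\lmd^\beta\min(x^{1+\eta},\lmd)^{1/2-2\beta}+\min\big(x^\eta\lmd^{2\beta},\lmd^{3/4}\big)\Big].
\end{equation}

\subsection{End of the proof of Proposition \ref{PropNL}}
Up to a logarithm, each dyadic sum above is dominated either by $x=1$ or by the point where the two entries of the minimum agree. In this sense the sum in \eqref{sumHH} is $O(\lmd^{2\beta}+\lmd^{e_1}+\lmd^{e_2})$, and the sum in \eqref{sumQ} is $O(\lmd^{3\beta}+\lmd^{e_3})$, where
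\[
e_1=0.48-\frac{2\delta}{1+\eta},\qquad e_2=\frac34-\frac{1.42\,\delta}\eta,\qquad e_3=\frac54-\frac{2.38\,\delta}{\eta+0.04}.
\]
The exponent $e_2$ occurs only if $\eta>2\delta$, and $e_3$ only if $\eta+2\beta>2\delta$.

Recall that $q=\delta/(1-\eta)$ and $\delta\ge0.166$. The inequality $\frac bs+\frac ct\ge\frac{(\sqrt b+\sqrt c)^2}{s+t}$ gives
\begin{align*}
q-e_1&\ge\tfrac12\delta(\sqrt2+1)^2-0.48>0.003,\\
q-e_2&\ge\delta(\sqrt{1.42}+1)^2-0.75>0.04,\\
2q-e_3&\ge2\delta(\sqrt{1.19}+1)^2/1.04-1.25>0.1 .
\end{align*}
Also $q-2\beta$ and $2q-3\beta$ exceed $0.1$. Since $\ep_\lmd\lmd^q=\kappa_*$, the sum of \eqref{sumQ} and \eqref{sumHH} is
\[
O\big(\ep_\lmd(\kappa_*+\kappa_*^2)\lmd^{-1/400}\big).
\]
All other contributions were $O(\kappa\ep_\lmd)$. This proves part (1).

For part (2), subtract the equations \eqref{half}, and likewise \eqref{nullid}, for the two solutions. Each resulting term has exactly one factor replaced by a difference. When $\eta=0$ we have $m=1$ and $\kappa_*=\kappa$. The sums in $x$ then converge without \eqref{crude} or the second bound in \eqref{sumQ}, which were the only estimates requiring $L^\infty$ in time control of both inputs. In the proof of \eqref{z} for $\nu\le1$, place the difference in $L^2$, using \eqref{L2}. Every remaining estimate uses only $X$ norms and is multilinear. So the same proof gives the bound $\kappa\varrho\,\ep_\lmd$. \qed

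\section{Space-time regularity and uniqueness}\label{SecEnd}

\subsection{Lengthening the time intervals}

\begin{proposition}\label{PropReg}
Consider a weak solution of class $B$ obeying \eqref{damped} on an open interval $J$. Let $\eta=\frac1{4000}$ and let $J'\subset J$ be compact. Then every component satisfies
\begin{equation}\label{claim}
\vn{\chi v_\lmd}_{X_{\lmd,n}}\ls\lmd^{-1/6}\qquad\text{for all }n\ge\lmd^\eta
\end{equation}
and all cutoffs $\chi$ at scale $n$ supported in $J'$.
\end{proposition}

\begin{proof}
We have $(\pt_t+n-\mathcal L)(\chi v_\lmd)=\chi S_\lmd+(\pt_t\chi+n\chi)v_\lmd$. By \eqref{inv}, \eqref{L2} and \eqref{fixed},
\begin{equation}\label{ellip}
\vn{\chi v_\lmd}_{X_{\lmd,n}}\ls\lmd^{-1/6}+\vn{\chi S_\lmd}_{Y_{\lmd,n}}\ls\lmd^{-1/6}\big(1+\lmd^{5/6}/n\big).
\end{equation}
This proves \eqref{claim} with $\eta=\frac56$. It also proves \eqref{claim} for any $\eta$ when $\lmd$ is bounded.

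Suppose that \eqref{claim} holds, for every compact $J'$, with some $\eta\in[\frac1{4000},\frac56]$. Let $\theta=10^{-6}$. We prove it with $\eta-\theta$. We may assume that $\lmd$ is large and $\lmd^{\eta-\theta}\le n\le\lmd^\eta$. Then an $O(1/n)$ neighborhood of $J'$ lies in a fixed compact subset of $J$.

For every $\nu$ we have $\nu^\eta/n_\nu\le\lmd^\eta/n\le\lmd^\theta$. By \eqref{cover}, hypothesis \eqref{hyp} holds with $\delta=\frac16$ and $R=\lmd^{2\theta}$. Moreover $\kappa_*\le\lmd^\theta$ and $\lmd/n\ge\lmd^{1/6}$. Proposition \ref{PropNL}(1) gives
\[
\vn{\chi S_\lmd}_{Y_{\lmd,n}}\ls\lmd^{-1/6}\lmd^{8\theta}\big(\lmd^{-(\eta-\theta)/6}+\lmd^{2\theta-1/2400}\big)\ls\lmd^{-1/6}.
\]
The first inequality in \eqref{ellip} completes the step. Finitely many steps prove the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{PropUniq}}
Let $\delta=0.166$, so that $\delta\le\frac16-\frac2{4000}$. By Proposition \ref{PropReg} and \eqref{cover}, both solutions satisfy \eqref{hyp} on $[-\frac34T,\frac34T]$ with $\eta=0$ and $R=1$, uniformly for large $n$.

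Let $\chi_j(t)=\chi(nt-j)$, $j\in\mathbb Z$, be a partition of unity with $\operatorname{supp}\chi\subset(-1,1)$. Put $N=\lfloor nT/2\rfloor$ and $w=v-v'$. Taking suprema also over the components, define
\[
a_j=\sup_\lmd\lmd^\delta\vn{\chi_jw_\lmd}_{X_{\lmd,n}},\qquad b_j=\sup_\lmd\lmd^\delta\vn{\chi_j(S-S')_\lmd}_{Y_{\lmd,n}}.
\]
These vanish for $j<0$, and $a_j\ls1$ for $j\le N+O(1)$. By Proposition \ref{PropNL}(2), there is an absolute constant $C$ such that
\[
b_j\ls n^{-\delta}\sum_{|i-j|\le C}a_i .
\]

Since $w$ vanishes for $t\le0$, Duhamel's formula gives
\[
w_\lmd=\sum_je^{nt-j}(\pt_t+n-\mathcal L)^{-1}\big(e^{j-nt}\chi_j(S-S')_\lmd\big).
\]
The $j$-th term vanishes for $nt\le j-1$. Hence \eqref{inv} gives, for $i\le N$,
\[
a_i\ls\sum_{j\le i+2}e^{i-j}b_j\ls n^{-\delta}\sum_{j\le i+C+2}e^{i-j}a_j .
\]
Let $\mathcal A=\max_{i\le N}e^{-2i}a_i$, which is finite. The last bound implies $\mathcal A\ls n^{-\delta}(\mathcal A+e^{-2N})$. So $\mathcal A\ls e^{-2N}$ for large $n$, and therefore
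\[
a_i\ls e^{-nT/2}\qquad\text{for } i\le nT/4+1 .
\]
Use \eqref{L2} and let $n\to\infty$. This shows that every $w_\lmd$ vanishes on $[0,T/4]$. Thus $(A,E)=(A',E')$ there, and $A_0=A_0'$ by \eqref{damped}. \qed

\end{document}
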